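\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\F{\mathbb{F}}
\newcommand\Fw{\mathbb{F}_p^{\omega}}
\newcommand\X{\mathrm{X}}
\newcommand\Y{\mathrm{Y}}
\newcommand\Zcal{\mathcal{Z}}
\newcommand\Dcal{\mathcal{D}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\Abr{\operatorname{Abr}}
\newcommand\Poly{\operatorname{Poly}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[The optimal degree in the ergodic $\Fw$ inverse theorem]{The optimal degree in the inverse theorem for the uniformity seminorms of $\Fw$-actions}
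\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergelson, Tao and Ziegler proved that the Host--Kra factor of order $k$ of an ergodic $\Fw$-system is generated by phase polynomials of bounded degree, and conjectured that degree $k$ suffices. This was known for $k \leq p+1$, and known to fail for $(p,k)=(2,5)$. We determine the optimal degree exactly, for every prime $p$ and every $k$. It equals $k$ if and only if $k \leq p+2$, and for fixed $p$ it is comparable to $p^{k/(2p-2)}$. In characteristic two its values are $1,2,3,4,6,8,12,16,24,\ldots$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gowers--Host--Kra seminorms}

Fix a prime $p$, and let $G = \Fw$ be the direct sum of countably many copies of $\F_p$. If $\F$ is any finite field of characteristic $p$, then $\F^\omega$ is isomorphic to $G$ as a group, so our results apply to it as well.

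\begin{definition}[Systems and seminorms]
A \emph{system} $\X = (X,\mu,(T_h)_{h \in G})$ is a standard probability space with a measure-preserving action of $G$. It is \emph{ergodic} if every invariant function is constant almost everywhere. Write $T_h f := f \circ T_h$. The \emph{Gowers--Host--Kra seminorms} of $f \in L^\infty(\X)$ are given by
$$ \|f\|_{U^1(\X)} := \lim_{n \to \infty} \| \E_{h \in \F_p^n} T_h f \|_{L^2(\X)}, \qquad
\|f\|_{U^{k+1}(\X)}^{2^{k+1}} := \lim_{n \to \infty} \E_{h \in \F_p^n} \| \overline{f}\, T_h f \|_{U^k(\X)}^{2^k}. $$
\end{definition}

These seminorms were introduced for $\Z$-actions by Host and Kra \cite{hk}. Their basic theory for $G$ is developed in \cite[Appendix A]{btz}.

\subsection{Universal characteristic factors}

Every system has a factor $\Zcal_{\leq k}(\X)$, its \emph{Host--Kra factor of order $k$}, such that $\|f\|_{U^{k+1}(\X)} = 0$ exactly when $\E(f|\Zcal_{\leq k}(\X)) = 0$. (In \cite{btz} it is denoted $\Zcal_{<k+1}(\X)$.) The system is \emph{of order $\leq k$} if it coincides with this factor.

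\begin{definition}[Polynomials]
Let $\T := \mathbb{R}/\Z$ and $\Delta_h := T_h - 1$. A measurable function $P \colon X \to \T$ is a \emph{polynomial of degree $<e$} if $\Delta_{h_1} \cdots \Delta_{h_e} P = 0$ almost everywhere for all $h_1,\ldots,h_e \in G$. We then call $\exp(2\pi i P)$ a \emph{phase polynomial}. The polynomials of degree $<e$ form a group $\Poly_{<e}(\X)$, taken to be $\{0\}$ for $e \leq 0$. We write $\Abr_{\leq e}(\X)$ for the factor generated by $\Poly_{<e+1}(\X)$, and call $\X$ \emph{Abramov of order $\leq e$} if this factor is all of $\X$.
\end{definition}

One always has $\Abr_{\leq k}(\X) \leq \Zcal_{\leq k}(\X)$, and a factor of a system of order $\leq k$ is again of order $\leq k$ \cite[Appendix A]{btz}. Let $C(p,k)$ be the least integer $C$ such that
$$ \Zcal_{\leq k}(\X) \leq \Abr_{\leq C}(\X) \quad \text{for every ergodic system } \X. $$
The following was known about this quantity.

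\begin{theorem}[Earlier results]\label{known}\
\begin{itemize}
\item[(i)] \textup{(Bergelson--Tao--Ziegler \cite{btz})} $C(p,k)$ is bounded in terms of $k$, and equals $k$ when $k < p$.
\item[(ii)] \textup{(Candela--Gonz\'alez-S\'anchez--Szegedy \cite[Theorem 1.12]{cgs-p})} $C(p,k) = k$ when $k \leq p+1$.
\item[(iii)] \textup{(Jamneshan--Shalom--Tao \cite{jst})} $C(2,5) > 5$.
\end{itemize}
\end{theorem}

The bound in (i) is not made explicit in \cite{btz}, where it is conjectured that $C(p,k)=k$ for all $p$ and $k$. Having disproved this, Jamneshan, Shalom and Tao \cite{jst} asked for the full range of $(p,k)$ in which the conjecture holds, and singled out $(2,4)$ as an unresolved case. A weaker statement is true in general: every ergodic system of order $\leq k$ is a \emph{factor} of an Abramov system of order $\leq k$ \cite{cgs-ext}. This has been extended to all groups of bounded exponent in \cite{jst-towers}. It does not, however, provide polynomials on the original system.

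\subsection{Main result}

For $1 \leq k \leq p$ put $D(p,k) := k$. Every $k \geq p+1$ can be written uniquely as
\begin{equation}\label{param}
k = (2n-1)(p-1) + d + d', \qquad n \geq 1, \quad 1 \leq d \leq p-1, \quad d' \in \{d,d+1\},
\end{equation}
and we then put
\begin{equation}\label{D-def}
D(p,k) := p^{n} d + p^{n-1} d'.
\end{equation}

\begin{theorem}[Optimal degree]\label{main}
For every prime $p$ and every $k \geq 1$ one has $C(p,k) = D(p,k)$. More precisely:
\begin{itemize}
\item[(i)] every ergodic $\Fw$-system of order $\leq k$ is Abramov of order $\leq D(p,k)$;
\item[(ii)] some ergodic $\Fw$-system of order $\leq k$ is not Abramov of order $\leq D(p,k)-1$.
\end{itemize}
\end{theorem}

The first values are as follows.
$$
\begin{array}{c|cccccccccccc}
k & 1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
p=2 & 1&2&3&4&6&8&12&16&24&32&48&64\\
p=3 & 1&2&3&4&5&8&9&12&15&24&27&36\\
p=5 & 1&2&3&4&5&6&7&12&13&18&19&24
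\end{array}
$$
By Bernoulli's inequality, $D(p,k) > k$ unless $k \leq p$ or $n=d=1$. This answers the question from \cite{jst}:

\begin{corollary}[Range of the Bergelson--Tao--Ziegler conjecture]\label{range}
One has $\Zcal_{\leq k}(\X) = \Abr_{\leq k}(\X)$ for all ergodic $\Fw$-systems $\X$ if and only if $k \leq p+2$.
\end{corollary}

The next corollary follows from Theorem \ref{main} and the defining property of $\Zcal_{\leq k}$.

\begin{corollary}[Sharp ergodic inverse theorem]
Let $\X$ be an ergodic $\Fw$-system, and let $f \in L^\infty(\X)$ satisfy $\|f\|_{U^{k+1}(\X)} > 0$. Then $\int_X f \overline{\phi}\, d\mu \neq 0$ for some phase polynomial $\phi$ of degree at most $D(p,k)$. This is false in general for any smaller degree.
\end{corollary}

\begin{remark}
For $k>p$ we have $p^n < D(p,k) \leq p^{n+1}$, where $n = \lceil (k-p)/(2p-2) \rceil$. The optimal degree is therefore exponential in $k$. In the finitary inverse theorem on $\F_p^n$, by contrast, degree $k$ always suffices \cite{tz}. One checks from \eqref{D-def} that $D(p,k+2) \leq 2D(p,k)$ for $k \geq 2$, with equality when $p=2$. Hence the best bound that is uniform in the characteristic is $D(2,k)$. This equals $2^{k/2}$ for even $k$, and $3 \cdot 2^{(k-3)/2}$ for odd $k \geq 3$.
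\end{remark}

\begin{remark}
By the correspondence principle in \cite[Theorem 1.5]{jst}, Corollary \ref{range} implies the strong (``measurable'') inverse conjecture \cite[Conjecture 1.3]{jst} for all $k \leq p+2$, and in particular for the $U^5(\F_2^n)$ norm. We make no claim about that finitary conjecture for larger $k$.
\end{remark}

\subsection{The Heisenberg example}\label{heis}

We illustrate the lower bound in the first case of failure, $k = p+3$. The proofs below do not depend on this sketch.

Let $H$ be the Heisenberg group over $\Z/p^2\Z$, with generators $g,g'$ and central element $z$ satisfying $gg' = g'gz$. The method of Section \ref{systems-sec} gives an ergodic system $\Y$ of order $\leq p+3$ on which $H$ acts freely by automorphisms, in such a way that each of $t := g-1$ and $t' := g'-1$ lowers the degree of a polynomial by two. The elements $g^p$ and $(g')^p$ commute, so the group $\Lambda$ that they generate does not contain $z^p$. Consider the factor $\X := \Y/\Lambda$.

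A polynomial on $\X$ is a $\Lambda$-invariant polynomial $P$ on $\Y$. Write $g^p - 1 = t^p + pt\eps(g)$, where $\eps(g)$ acts invertibly on polynomials, and similarly for $g'$. Invariance under $(g')^p$ gives $p t' P = -\eps(g')^{-1} (t')^p P$. Invariance under $g^p$ then gives
$$ g'(z^p-1)P = (g^p-1)t'P = t^p t' P - t\, \eps(g) \eps(g')^{-1} (t')^p P. $$
The right-hand side vanishes if $P$ has degree less than $2p+2$. Such polynomials therefore cannot detect the non-trivial automorphism $z^p$ of $\X$, and $C(p,p+3) \geq 2p+2$.

The example of \cite{jst} is the precursor of this one. It is also built from two quadratic polynomials and a root of one of them, although it is analysed there by means of nilspace cocycles. The calculation above is closer in spirit to the dimension subgroup problem for integral group rings \cite{rips, passi}.

\subsection{Overview of the structure of the paper}

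Sections \ref{red-sec}--\ref{sep-sec} prove Theorem \ref{main}(i). The structure theory of \cite{cgs-p, cgs-aff} reduces the problem to separating the points of a finite nilspace by polynomials. We give such a nilspace coordinates in $\{0,\ldots,p-1\}$, computed by a carrying procedure like the reduction to a fundamental domain in a nilmanifold (cf.\ \cite{bl}). A carry at level $\ell$ raises degrees to about $p^{\ell/(p-1)}$. The main observation is that its effect can be removed, except on terms containing two variables of weight at least $\ell$. Only the levels $\ell \leq k/2$ then contribute, and an exact count gives $D(p,k)$.

Sections \ref{systems-sec} and \ref{ring-sec} prove Theorem \ref{main}(ii), using the Heisenberg group over $\Z/p^{2n}\Z$. To reach the exact constant, the identity of Section \ref{heis} is replaced by one involving a product over all cyclic subgroups of order $p^n$ in $(\Z/p^n\Z)^2$. Appendix \ref{app} contains the elementary facts about degrees modulo powers of $p$ that both halves use.

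From now on $D := D(p,k)$.

\section{Reduction to finite nilspaces}\label{red-sec}

We use the language of nilspaces \cite{acs, c1, c2}. For an abelian group $A$, the nilspace $\Dcal_\ell(A)$ has as its cubes the maps $\{0,1\}^s \to A$ of degree at most $\ell$. A \emph{$p$-filtered group} will mean an abelian group with a filtration
$$ \Gamma = \Gamma_1 \geq \Gamma_2 \geq \ldots \geq \Gamma_{k+1} = \Gamma_{k+2} = \ldots = 0, \qquad p\Gamma_\ell \subset \Gamma_{\ell+p-1}. $$
It is a $k$-step nilspace. Its cubes are the finite sums of maps $c \cdot \gamma$ with $\gamma \in \Gamma_\ell$ and $c$ a cube of $\Dcal_\ell(\Z)$, where $\ell \geq 1$ may vary.

\begin{theorem}[Candela--Gonz\'alez-S\'anchez--Szegedy]\label{cgs}
Every ergodic system of order $\leq k$ is isomorphic to a compact $k$-step nilspace, equipped with Haar measure, on which $G$ acts by translations. This nilspace can be taken to be the image of a $p$-filtered group under a fibration.
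\end{theorem}

The first assertion is \cite[Theorem 1.9]{cgs-p}, which also shows that the nilspace is $p$-homogeneous. The second then follows from \cite[Theorem 4.3]{cgs-aff}, in the form recorded in \cite[Section 4]{cgs-ext}. We also need three general facts.

\begin{itemize}
\item[(N1)] A $k$-step nilspace $N$ has canonical factors $\pi_\ell \colon N \to N_\ell$, with $N_0$ a point and $N_k = N$. An abelian \emph{structure group} $A_\ell$ acts freely on $N_\ell$, and its orbits are the fibres of $N_\ell \to N_{\ell-1}$. Two cubes of $N_\ell$ with the same projection to $N_{\ell-1}$ differ by a cube of $\Dcal_\ell(A_\ell)$ \cite[Section 3.2.3]{c1}.
\item[(N2)] If $\Pi \colon \Gamma \to N$ is a fibration from a $p$-filtered group, there are surjective homomorphisms $\Pi_\ell \colon \Gamma_\ell \to A_\ell$, vanishing on $\Gamma_{\ell+1}$, such that $\pi_\ell \Pi(y + \gamma) = \pi_\ell \Pi(y) + \Pi_\ell(\gamma)$ for all $y \in \Gamma$ and $\gamma \in \Gamma_\ell$ \cite[Proposition 3.3.2, Lemma 3.3.8]{c1}.
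\item[(N3)] A compact $k$-step nilspace is the inverse limit, along continuous fibrations, of a sequence of compact $k$-step nilspaces whose structure groups are Lie groups \cite[Theorem 2.7.3]{c2}.
\end{itemize}

\begin{theorem}[Reduction of the upper bound]\label{sep}
Let $N$ be a finite $k$-step nilspace admitting a fibration $\Pi \colon \Gamma \to N$ from a $p$-filtered group. Then the points of $N$ are separated by functions $P \colon N \to \T$ with the following property: for every $s$ and every morphism $\phi \colon \Dcal_1(\Z^s) \to N$, the function $P \circ \phi$ is a polynomial of degree at most $D$ on $\Z^s$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(i) assuming Theorem \ref{sep}]
Let $X$ be a nilspace as in Theorem \ref{cgs}, and let $\pi \colon X \to N$ be one of the fibrations in (N3). Then $N$ is the image of a $p$-filtered group under a fibration. By (N2) its structure groups are annihilated by $p$. Being compact Lie groups, they are finite, and so $N$ is finite.

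Let $P$ be one of the functions in Theorem \ref{sep}. Since $G$ acts by translations, the map $v \mapsto \pi(T_{v_1 h_1 + \ldots + v_{D+1} h_{D+1}} x)$ is a morphism from $\Dcal_1(\Z^{D+1})$ to $N$, for any $x \in X$ and $h_1,\ldots,h_{D+1} \in G$. Hence $\Delta_{h_1} \cdots \Delta_{h_{D+1}} (P \circ \pi) = 0$. As $N$ varies we obtain countably many continuous polynomials of degree at most $D$ that separate the points of $X$. They therefore generate its Borel $\sigma$-algebra.
\end{proof}

\section{Coordinates on a finite nilspace}\label{coord-sec}

A \emph{weighted lattice} is a group $\Z^s$ with a positive integer weight $w_i$ attached to each coordinate. We regard it as the nilspace $\prod_i \Dcal_{w_i}(\Z)$. The monomial $\binom{x}{e} := \prod_i \binom{x_i}{e_i}$ has \emph{weight} $\sum_i e_i w_i$. An \emph{integer polynomial of weight $\leq j$} is an integer combination of monomials of weight at most $j$. Equivalently, it is a rational polynomial of weighted degree at most $j$ that takes integer values on $\Z^s$. By the second description, substituting for each $x_i$ an integer polynomial of weight $\leq w_i$ does not increase the weight. In particular, an integer polynomial of weight $\leq j$ is a morphism to $\Dcal_j(\Z)$.

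Let $N$ and $\Pi$ be as in Theorem \ref{sep}. Identify $A_\ell$ with $\F_p^{r_\ell}$, and choose $\gamma_{\ell,1},\ldots,\gamma_{\ell,r_\ell} \in \Gamma_\ell$ that are mapped by $\Pi_\ell$ to the standard basis. Consider the weighted lattice of tuples $x = (x_1,\ldots,x_k)$, where the entries of $x_\ell \in \Z^{r_\ell}$ have weight $\ell$. On it define the morphism
$$ \psi(x) := \Pi\Big( \sum_{\ell,i} x_{\ell,i} \gamma_{\ell,i} \Big). $$
We write $x_{<\ell}$, $x_{\leq \ell}$, $x_{>\ell}$ for the corresponding groups of blocks. By (N2), $\pi_\ell \psi(x)$ depends only on $x_{\leq \ell}$, and adding $v$ to $x_\ell$ translates it by $v \bmod p$. So by (N1), each point of $N$ equals $\psi(u)$ for a unique $u$ with entries in $\{0,\ldots,p-1\}$. We call these entries the \emph{digits} of the point.

\begin{lemma}[Lifting]\label{lift}
Let $\alpha$ be a morphism from a weighted lattice to $N$, and let $0 \leq \ell \leq k$. Suppose that for $1 \leq j \leq \ell$ we are given $r_j$-tuples $\beta_j$ of integer polynomials of weight $\leq j$, such that $\pi_\ell \alpha = \pi_\ell \psi(\beta_1,\ldots,\beta_\ell,0,\ldots,0)$. Then there are $r_j$-tuples $\beta_j$ of integer polynomials of weight $\leq j$, for $\ell < j \leq k$, such that $\alpha = \psi(\beta_1,\ldots,\beta_k)$.
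\end{lemma}

\begin{proof}
By induction it suffices to construct $\beta_{\ell+1}$ so that the hypothesis holds for $\ell+1$. The morphisms $\pi_{\ell+1}\alpha$ and $\pi_{\ell+1}\psi(\beta_{\leq \ell},0)$ have the same projection to $N_\ell$. By (N1) their difference $b$ is a morphism to $\Dcal_{\ell+1}(\F_p^{r_{\ell+1}})$.

Let $\partial_i$ be the difference operator in the $i$-th coordinate. The value $\partial_i b(x)$ is the alternating sum of $b$ over the $w_i$-dimensional cube which equals $x$ at every vertex but the last, where the $i$-th coordinate is increased by one. Taking sums of such cubes in disjoint sets of directions, we see that $\partial^e b(x)$ is an alternating sum of $b$ over a cube of dimension $\sum_i e_i w_i$. It therefore vanishes when this dimension exceeds $\ell+1$. By Newton's interpolation formula, $b$ is a combination of monomials of weight at most $\ell+1$. Lifting the coefficients to $\Z^{r_{\ell+1}}$ gives $\beta_{\ell+1}$.
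\end{proof}

The next lemma is where the condition $p\Gamma_\ell \subset \Gamma_{\ell+p-1}$ is used in full.

\begin{lemma}[Carrying]\label{carry}
Let $1 \leq \ell \leq k$, and let $u,m \in \Z^{r_\ell}$ be variables of weights $\ell$ and $\ell+p-1$ respectively. There is a map $\sigma_\ell$ such that
$$ \psi(x_{<\ell}, u+pm, x_{>\ell}) = \psi\big(x_{<\ell}, u, \sigma_\ell(x_{<\ell},u,m,x_{>\ell})\big) $$
identically, and such that for each $j > \ell$ the $j$-th block of $\sigma_\ell$ consists of integer polynomials of weight $\leq j$.
\end{lemma}

\begin{proof}
Since $p\gamma_{\ell,i} \in \Gamma_{\ell+p-1}$, the left-hand side is a morphism in the weighted variables $(x_{<\ell},u,m,x_{>\ell})$. Its projection to $N_\ell$ is $\pi_\ell \psi(x_{<\ell},u,0)$. Now apply Lemma \ref{lift}.
\end{proof}

The digits of $\psi(x)$ can now be computed one block at a time. Put $x^{(0)} := x$, and for $\ell = 1,\ldots,k$ define
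\begin{equation}\label{algo}
x^{(\ell-1)}_\ell = u_\ell + p m_\ell, \qquad
x^{(\ell)} := \big( u_{\leq \ell},\ \sigma_\ell(u_{<\ell},u_\ell,m_\ell,x^{(\ell-1)}_{>\ell}) \big),
\end{equation}
where $u_\ell$ has entries in $\{0,\ldots,p-1\}$. Then $\psi(x^{(\ell)}) = \psi(x)$ for every $\ell$, so $u_1,\ldots,u_k$ are the digits of $\psi(x)$.

\section{Construction of separating polynomials}\label{sep-sec}

\begin{definition}[Admissible polynomials]
An \emph{admissible term} on a weighted lattice is a function $c\, p^{-\nu-1} \binom{x}{e} \bmod 1$, where $c \in \Z$, $\nu \geq 0$, and the weight $w$ of the monomial satisfies $w + \nu(p-1) \leq k$. A finite sum of admissible terms is an \emph{admissible polynomial}.
\end{definition}

Admissibility is preserved when each variable is replaced by an integer polynomial of at most the same weight.

\begin{lemma}[Effect of a carry]\label{effect}
Let $Q$ be an admissible polynomial in $x$, and let $1 \leq \ell \leq k$. Then
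\begin{multline*}
Q\big(x_{<\ell},u,\sigma_\ell(x_{<\ell},u,m,x_{>\ell})\big) \\
= R(x_{<\ell},u) + Q'(x_{<\ell},u+pm,x_{>\ell}) + S(x_{<\ell},u,m,x_{>\ell}).
\end{multline*}
Here $R$ is a $\T$-valued function, $Q'$ is an admissible polynomial in $x$, and $S$ is a sum of admissible terms whose exponents in the variables $u,m,x_{>\ell}$ add up to at least two.
\end{lemma}

\begin{proof}
The left-hand side is admissible in $(x_{<\ell},u,m,x_{>\ell})$. Put the terms that involve neither $m$ nor $x_{>\ell}$ into $R$. Of the others, put those whose exponents in $u,m,x_{>\ell}$ add up to at least two into $S$. Each remaining term is a single entry of $m$ or of $x_{>\ell}$, multiplied by a term in $x_{<\ell}$. In the case of $x_{>\ell}$, put it into $Q'$. In the case of $m$, write
$$ \frac{c\, m_i}{p^{\nu+1}} \binom{x_{<\ell}}{e} = \frac{c\,(u_i+pm_i)}{p^{\nu+2}} \binom{x_{<\ell}}{e} - \frac{c\, u_i}{p^{\nu+2}} \binom{x_{<\ell}}{e}. $$
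The second term on the right goes into $R$. The first is an admissible term in $x$, evaluated at $x_\ell = u+pm$: the weight has decreased by $p-1$ while $\nu$ has increased by one. It goes into $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
Fix $1 \leq j \leq k$ and $1 \leq i \leq r_j$. Start with the admissible polynomial $Q_{j-1}(x) := x_{j,i}/p$. For $\ell = j-1,\ldots,1$ apply Lemma \ref{effect} to $Q_\ell$, and call the resulting functions $R_\ell$, $Q_{\ell-1}$, $S_\ell$. Define a function on $N$ in terms of the digits by
$$ P_{j,i} := \frac{u_{j,i}}{p} - \sum_{\ell<j} R_\ell(u_{\leq \ell}). $$
If the digits of two points first differ in the $j$-th block, then some $P_{j,i}$ separates them.

In the notation of \eqref{algo} we have $u_{j,i}/p = Q_{j-1}(x^{(j-1)})$, and for $\ell<j$,
$$ Q_\ell(x^{(\ell)}) = R_\ell(u_{\leq \ell}) + Q_{\ell-1}(x^{(\ell-1)}) + S_\ell(u_{<\ell},u_\ell,m_\ell,x^{(\ell-1)}_{>\ell}). $$
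Summing over $\ell$ gives
\begin{equation}\label{tele}
P_{j,i}(\psi(x)) = Q_0(x) + \sum_{\ell<j} S_\ell(u_{<\ell},u_\ell,m_\ell,x^{(\ell-1)}_{>\ell}).
\end{equation}

Let $\phi \colon \Dcal_1(\Z^s) \to N$ be a morphism. By Lemma \ref{lift} with $\ell=0$ we have $\phi = \psi(x)$, where each $x_t$ is now a tuple of integer polynomials of degree at most $t$ on $\Z^s$. All quantities in \eqref{algo} become functions on $\Z^s$. The function $Q_0(x)$ has degree at most $k \leq D$.

For the other terms we use the classes $\Fcal_\ell(L)$ of Definition \ref{F-def}. We claim that the entries of $x^{(\ell-1)}_t$ lie in $\Fcal_\ell(t)$ for all $t$. This is clear for $\ell=1$. If it holds for $\ell$, then by Lemma \ref{digit} the entries of $u_\ell$ lie in $\Fcal_\ell(\ell)$, and those of $m_\ell$ lie in $\Fcal_\ell(\ell+p-1)$. By Lemma \ref{mono}(i) the entries of $x^{(\ell)}_t$ then lie in $\Fcal_\ell(t) \subset \Fcal_{\ell+1}(t)$. This proves the claim.

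Thus each argument of $S_\ell$ in \eqref{tele} lies in $\Fcal_\ell(w)$, where $w$ is the weight of the corresponding variable. The variables $u,m,x_{>\ell}$ have weight at least $\ell$, so $S_\ell$ has no terms unless $2\ell \leq k$. In that case Lemma \ref{mono}(ii) shows that each of its terms has degree at most $W(\ell) + W_\ell(k-\ell)$. By Lemma \ref{weights}(iii) this is at most $D$.
\end{proof}

This completes the proof of Theorem \ref{main}(i).

\section{Reduction of the lower bound to a group ring identity}\label{systems-sec}

\subsection{Systems with a prescribed group of automorphisms}

Let $H$ be a finite group. Fix a finite list of pairs $(\eta,\ell)$, with $\eta \in H$ and $\ell \geq 1$, such that the elements $\eta$ generate $H$. Let $(\eta_i,\ell_i)_{i \geq 1}$ run through this list periodically. Identify $G$ with $\bigoplus_i \F_p^{\ell_i}$, a dense subgroup of $\Omega := \prod_i \F_p^{\ell_i}$. Let $|\cdot| \colon \F_p \to \{0,\ldots,p-1\}$ be the standard section. For $u = (u_i)_{i \geq 1} \in \Omega$ put
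$$ \phi_i(u) := \eta_i^{|u_{i,1}| \cdots |u_{i,\ell_i}|}, \qquad \theta_t(u) := \phi_1(u) \cdots \phi_t(u). $$
(The exponents are the basic non-classical monomials of \cite{tz}.) Let $\Y$ be the space $\Omega \times H$ with Haar measure and the action
$$ T_h(u,y) := \big(u+h,\ \theta_t(u+h)\, \theta_t(u)^{-1} y\big). $$
Here $t$ is any integer such that $h$ is supported on the first $t$ blocks; the result does not depend on its choice.

Right multiplication by $H$ commutes with this action. The formula $(\eta P)(u,y) := P(u,y\eta)$ therefore makes each $\Poly_{<e}(\Y)$ a left $\Z[H]$-module. For $L \in \Z$ define
$$ J_L := \{ \alpha \in \Z[H] : \alpha \Poly_{<e}(\Y) \subset \Poly_{<e-L}(\Y) \text{ for all } e \}. $$
These are two-sided ideals. They satisfy $J_L J_{L'} \subset J_{L+L'}$, and $J_L = \Z[H]$ for $L \leq 0$.

\begin{proposition}[Degree lowering]\label{lower}
For each pair $(\eta,\ell)$ in the list, $\eta - 1 \in J_\ell$. The system $\Y$ is ergodic.
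\end{proposition}

\begin{proof}
Since $\eta$ commutes with the operators $\Delta_h$, it suffices to show that $\eta Q = Q$ for all $Q \in \Poly_{<\ell}(\Y)$. Write $\|\cdot\|$ for the distance to zero in $\T$. Given $\eps>0$, choose a function $Q'$ of $y,u_1,\ldots,u_t$ alone, for some $t$, such that $\int \|Q-Q'\| \leq \eps$.

Take a large $i>t$ with $(\eta_i,\ell_i) = (\eta,\ell)$, and let $b_1,\ldots,b_\ell$ be the standard basis of the $i$-th block. On the event $E := \{u_i = 0,\ \theta_{i-1}(u) = y\}$ we have
$$ T_{v \cdot b}(u,y) = (u + v \cdot b,\ y \eta^{v_1 \cdots v_\ell}) \qquad (v \in \{0,1\}^\ell). $$
Hence $\Delta_{b_1} \cdots \Delta_{b_\ell} Q' = \eta Q' - Q'$ on $E$. The same derivative of $Q$ vanishes, so $\int_E \|\eta Q' - Q'\| \leq 2^\ell \eps$.

There is a constant $B$ such that, for any $B$ consecutive indices $j$, every element of $H$ is an ordered product of the corresponding $\eta_j^{c_j}$ with $c_j \in \{0,1\}$. Each $\phi_j$ takes each of the values $1$ and $\eta_j$ with probability at least $p^{-\ell_j}$. So if $i > t+B$, the conditional probability of $E$ given $y,u_1,\ldots,u_t$ is at least $c := p^{-(B+1)\max_j \ell_j}$. It follows that $\int \|\eta Q' - Q'\| \leq 2^\ell \eps/c$. Letting $\eps \to 0$ gives $\eta Q = Q$.

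In particular, a $G$-invariant $\T$-valued function is $H$-invariant. It is thus a $G$-invariant function on $\Omega$, and hence constant.
\end{proof}

\begin{example}\label{easy}
Take $H = \Z/p\Z$ and the single pair $(1,k)$. The coordinate $y/p$ has degree at most $k$, and the coordinates $u_{i,j}/p$ have degree one. So $\Y$ is of order $\leq k$. By Proposition \ref{lower}, every polynomial of degree less than $k$ is independent of $y$. This proves Theorem \ref{main}(ii) for $k \leq p$.
\end{example}

\subsection{Heisenberg systems}

Now let $k \geq p+1$, and let $n,d,d'$ be as in \eqref{param}. Put
$$ q := p^n, \qquad r := p^{n-1}, \qquad \text{so that} \quad D = qd + rd'. $$
In one case we shall need a square root of the central generator. Accordingly let $\delta := 1$ if $p = d' = 2$, and $\delta := 0$ otherwise, and put $\kappa := d+d'-\delta$. In all cases
\begin{equation}\label{kappa}
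d \leq \kappa \leq pd, \qquad \kappa + \delta(p-1) = \kappa + \delta(p-1)d = d+d'.
\end{equation}

Let $H$ be the set of triples $(\alpha,\beta,\gamma) \in (\Z/q^2\Z)^2 \times \Z/p^\delta q^2\Z$, with the group law
$$ (\alpha,\beta,\gamma)(\alpha',\beta',\gamma') := (\alpha+\alpha',\ \beta+\beta',\ \gamma+\gamma'-p^\delta \alpha'\beta). $$
Put $g := (1,0,0)$, $g' := (0,1,0)$, $z_* := (0,0,1)$, and $z := z_*^{p^\delta}$. Then $z$ is central of order $q^2$, and $gg' = g'gz$. The elements $g^q$ and $(g')^q$ commute. The subgroup $\Lambda$ that they generate does not contain
$$ \zeta := z^{qr}, $$
which is a central element of order $p$.

Let $\Y$ be the system associated with the list $(g,d)$, $(g',d')$, $(g^p,d')$, $(z_*,\kappa)$. By Proposition \ref{lower},
\begin{equation}\label{levels}
g-1 \in J_d, \qquad g'-1,\ g^p-1 \in J_{d'}, \qquad z_*-1 \in J_\kappa, \qquad z-1 \in J_{d+d'}.
\end{equation}
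The last inclusion holds because $g'g(z-1) = (g-1)(g'-1)-(g'-1)(g-1)$.

\begin{lemma}\label{order}
The system $\Y$ is Abramov of order $\leq k$.
\end{lemma}

\begin{proof}
Fix $(u,y)$ and $t$. Let $h$ range over the first $t$ blocks of $G$, which we parametrise by reducing a lattice $\Z^s$ modulo $p$. Consider the maps $\Z^s \to H$ that are represented by triples in $\Fcal_1(d) \times \Fcal_1(d') \times \Fcal_1(\kappa)$. By Lemmas \ref{digit}(i) and \ref{mono}(i), and by \eqref{kappa}, these maps are closed under multiplication. They include the constants.

Each function $h \mapsto |u_{i,j}+h_{i,j}|$ lies in $\Fcal_1(1)$ by Lemma \ref{digit}(ii). So each $h \mapsto \phi_i(u+h)$ is one of our maps; for the pair $(g^p,d')$ we use that $p\Fcal_1(d') \subset \Fcal_1(d)$. Hence so is the $H$-coordinate of $T_h(u,y)$.

Since $W_1(L)=L$, the coordinate functions $\alpha/q^2$, $\beta/q^2$ and $\gamma/(p^\delta q^2)$ on $\Y$ therefore have degree at most $d+d'+(2n-1)(p-1) = k$. Together with the functions $u_{i,j}/p$ they generate $\Y$.
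\end{proof}

\begin{theorem}[Reduction of the lower bound]\label{ident}
If $P \in \Poly_{<D}(\Y)$ is fixed by $g^q$ and $(g')^q$, then it is fixed by $\zeta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(ii) assuming Theorem \ref{ident}]
By Example \ref{easy} we may assume $k \geq p+1$. Let $\X$ be the factor $\Omega \times H/\Lambda$ of $\Y$. It is ergodic, and by Lemma \ref{order} it is of order $\leq k$. The central element $\zeta \notin \Lambda$ acts on $\X$ without fixed points. By Theorem \ref{ident} it preserves every polynomial of degree less than $D$ on $\X$. These polynomials therefore do not generate $\X$.
\end{proof}

\section{The group ring identity}\label{ring-sec}

It remains to prove Theorem \ref{ident}. Fix $P$ as in that theorem. Let $M := \Z[H]P$, and let $I$ be the augmentation ideal of $\Z[H]$. Then $J_D M = 0$ and $I \subset J_1$, so $I$ acts nilpotently on $M$.

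Write $\varphi$ for Euler's function, $f_i(x) := x^{p^i}-1$, and $\Phi_i$ for the cyclotomic polynomial of order $p^i$. Thus $f_i = (x-1)\Phi_1 \cdots \Phi_i$, and
\begin{equation}\label{eis}
\Phi_i(x) = (x-1)^{\varphi(p^i)} + p\,\eps_i(x), \qquad \eps_i \in \Z[x], \quad \eps_i(1) = 1.
\end{equation}
For $w \in H$, the element $\eps_i(w)$ acts invertibly on $M$, and its inverse is a polynomial in $w$. For $1 \leq j \leq n$ put
$$ F_j := \prod_{i=j}^n f_i^{\varphi(p^{n-i})}. $$

\subsection{Additional invariance}

The first lemma makes precise how multiplication by $p$ can be exchanged for many derivatives.

\begin{lemma}[Exchanging $p$ for derivatives]\label{slope}
Let $1 \leq j \leq n$, and put $\lambda := d\varphi(p^j)$ and $K_L := \sum_{m \geq 0} p^m J_{L-m\lambda}$.
\begin{itemize}
\item[(i)] If $w \in \{g,g'\}$, then $K_L\, f_{j-1}(w) P \subset J_{L-(n-j)\lambda} P$.
\item[(ii)] If $w \in H$ and $w-1 \in J_\rho$, where $d \leq \rho \leq pd$, then $f_i(w) \in K_{\rho p^{j-1} + (i-j+1)\lambda}$ for all $i \geq j$.
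\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $a := n-j$, $P' := f_{j-1}(w)P$ and $\tau := (w-1)^{\varphi(p^j)} \in J_\lambda$. Let $\mathfrak{b}$ be the ideal $(p,\tau)$ of $\Z[w]$. Since $w^q P = P$, the product $\Phi_j(w) \cdots \Phi_n(w)$ annihilates $P'$. Expanding it by \eqref{eis} gives $p^{a+1} P' \in \tau \mathfrak{b}^a P'$, and so $\mathfrak{b}^{a+1}P' = \tau \mathfrak{b}^a P'$. By iteration, $p^m P' \in \tau^{m-a}\mathfrak{b}^a P'$ for $m \geq a$. Thus $p^m P' \in J_{(m-a)\lambda} P$ for all $m \geq 0$, which gives (i).

(ii) We have $K_L K_{L'} \subset K_{L+L'}$, $J_L \subset K_L$ and $p \in K_\lambda$. By \eqref{eis} and the bounds on $\rho$, the factor $\Phi_m(w)$ lies in $K_{\rho\varphi(p^m)}$ when $1 \leq m<j$, and in $K_\lambda$ when $m \geq j$. Multiplying these factors together with $w-1$ gives (ii).
\end{proof}

\begin{lemma}[Passing to the centre]\label{centre}
Let $1 \leq j \leq n$.
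\begin{itemize}
\item[(i)] $F_j(z)P$ is fixed by $g^{p^{j-1}}$ and by $(g')^{p^{j-1}}$.
\item[(ii)] $F_j(g)(g')^c P = (g')^c F_j(z^c) P$ for every integer $c \geq 0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{slope}(ii) to $z_*$. In view of \eqref{kappa}, for $i \geq j$ we obtain
$$ f_i(z) = f_{i+\delta}(z_*) \in K_{p^{j-1}(pd+d') + (i-j)\lambda}. $$
Moreover,
$$ \sum_{i=j}^n \varphi(p^{n-i}) = p^{n-j}, \qquad \sum_{i=j}^n (i-j)\varphi(p^{n-i}) = \sum_{m=1}^{n-j} p^{n-j-m} \geq n-j. $$
Hence $F_j(z) \in K_{D+(n-j)\lambda}$. By Lemma \ref{slope}(i), $F_j(z) f_{j-1}(w)P \in J_D P = 0$ for $w = g,g'$. Since $z$ is central, (i) follows.

(ii) We have $F_j(g)(g')^c = (g')^c F_j(gz^c)$, so it suffices to show that $F_j(gz^c)P = F_j(z^c)P$. For $j=n$ this holds because $g^q P = P$. Suppose that it holds for $j+1$. The vector $F_{j+1}(z^c)P$ lies in $\Z[z] F_{j+1}(z)P$, so by (i) it is fixed by $g^{p^j}$. Thus $f_j(gz^c)$ and $f_j(z^c)$ agree on $\Z[z]F_{j+1}(z^c)P$, and the claim for $j$ follows.
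\end{proof}

\subsection{A relation in two commuting variables}

Let
$$ \Psi(x,y) := \prod_{c=0}^{q-1} (x y^c - 1) \prod_{c=0}^{r-1} (x^{pc} y - 1) \in \Z[x,y]. $$
There is one factor for each cyclic subgroup of order $q$ in $(\Z/q\Z)^2$, so $\Psi$ vanishes in the group ring of that group. We need a more precise statement.

\begin{lemma}[Decomposition of $\Psi$]\label{decomp}
There are $E_1,\ldots,E_{n+1} \in \Z[x,y]$, with $E_n(1,1) \equiv 1 \pmod p$, such that
\begin{equation}\label{Psi}
\Psi = \sum_{j=1}^n E_j\, F_j(x) f_{j-1}(y) + E_{n+1} f_n(y).
\end{equation}
\end{lemma}

\begin{proof}
We first show that $F_j(x)$ divides $\Psi(x,\xi')$ whenever $\xi'$ is a complex root of $f_j$. The roots of $F_j$ are the roots of unity $\xi$ of order $p^i$ with $0 \leq i \leq n$. The multiplicity of $\xi$ is $p^{n-m}$, where $m := \max(i,j)$. If the order of $\xi$ is at most that of $\xi'$, then $\xi(\xi')^c = 1$ for at least $q/p^m$ values of $c \in [0,q)$. Otherwise $\xi'$ is a power of $\xi^p$, and $\xi^{pc}\xi' = 1$ for at least $r/p^{m-1}$ values of $c \in [0,r)$. In both cases at least $p^{n-m}$ factors of $\Psi(x,\xi')$ vanish at $x = \xi$, as required. It follows that the remainder of $\Psi$ on division by the monic polynomial $F_j(x)$ is a multiple of $f_j(y)$.

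Note that $f_0(y) = y-1$ divides $\Psi$. Suppose inductively that
$$ \Psi = \sum_{i<j} E_i F_i(x) f_{i-1}(y) + \Psi_j f_{j-1}(y). $$
Write $\Psi_j = E_j F_j(x) + U$ with $\deg_x U < \deg F_j$. Since $F_j$ divides $F_i$ for $i<j$, the polynomial $U f_{j-1}(y)$ is the remainder of $\Psi$ on division by $F_j(x)$. It thus has the form $\Psi_{j+1} f_j(y)$. After $n$ steps we reach \eqref{Psi}.

Finally, reduce modulo $p$ and expand in $t = x-1$ and $t' = y-1$. The lowest homogeneous part of $\Psi$ is
$$ (t')^r \prod_{c=0}^{q-1} (t+ct') = t^q (t')^r - t^r (t')^q. $$
On the right of \eqref{Psi} we have $f_n(y) \equiv (t')^q$ and $F_j(x) \equiv t^{\deg F_j}$, with $\deg F_j > q$ for $j<n$. So the coefficient of $t^q (t')^r$ there is $E_n(1,1)$.
\end{proof}

\subsection{The error terms}

Let $M' := I(\zeta-1)M$. This is a submodule of $M$.

\begin{lemma}[Error terms]\label{error}
If $1 \leq j < n$, $c \geq 0$ and $c' := c + p^{j-1}$, then $(F_j(z^{c'}) - F_j(z^c))P \in M'$.
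\end{lemma}

\begin{proof}
We first treat $z$ as an indeterminate. Put $s := z-1$, and let $\mathfrak{a}$ be the ideal $(p,s^r)$ of $\Z[z]$. It contains $f_{n-1}(z)$, and it contains $\Phi_m(z)$ for $m \geq n$. Hence $f_m(z) \in \mathfrak{a}^{\max(m-n+2,0)}$ for all $m \geq 0$.

Let $b_i := f_i^{p^{n-1-i}}$, so that $F_j = f_n \prod_{i=j}^{n-1} b_i^{p-1}$. We have $f_n(z^c) \in f_n(z)\Z[z]$. Also $b_i(z^c) \in \mathfrak{a}$, since $b_i(x) \equiv (x-1)^r$ modulo $p$. We claim that
\begin{equation}\label{lip}
f_n(z^{c'}) - f_n(z^c) \in f_n(z)\,\mathfrak{a}^{j-1}, \qquad b_i(z^{c'}) - b_i(z^c) \in \mathfrak{a}^j.
\end{equation}
The first difference equals $z^{qc} f_{n+j-1}(z)$, which gives the first inclusion. The second difference is
$$ \sum_{l=1}^{p^{n-1-i}} \pm \binom{p^{n-1-i}}{l} z^{clp^i} \big(z^{lp^{i+j-1}} - 1\big). $$
If $p^v$ exactly divides $l$, the $l$-th summand is a multiple of $p^{n-1-i-v} f_{i+j-1+v}(z)$, which lies in $\mathfrak{a}^j$. This proves \eqref{lip}.

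Replace $c$ by $c'$ in one factor of $F_j$ at a time. We find that $F_j(z^{c'}) - F_j(z^c) = f_n(z) V$, where
$$ V \in \mathfrak{a}^{(p-1)(n-j)+j-1} \subset \mathfrak{a}^{n+p-3}. $$
Also $V$ vanishes at $z=1$, because $b_{n-1}$ does. Inspecting the generators of $\mathfrak{a}^{n+p-3}$, we conclude that
\begin{equation}\label{three}
V \in \big(p^{n-1}s,\ p^{n-2}s^{(p-1)r},\ s^q\big).
\end{equation}

We now let $z$ act on $M$, and treat the three generators in \eqref{three} separately. By \eqref{levels}, $s^q \in J_D$, so $s^q M = 0$. It follows from \eqref{eis} that on $M$, for each $m \geq 0$, the operator $f_{n+m}(z)$ is $p^m f_n(z)$ times an invertible polynomial in $z$. Since $f_{2n-1}(z) = \zeta-1$, we obtain $p^{n-1}s f_n(z)P \in M'$.

It remains to show that $p^{n-2}s^{(p-1)r} f_n(z)P = 0$. If $p \geq 3$, then $(p-1)r(d+d') \geq D$, so $s^{(p-1)r}M=0$. If $p=2$, then $d=1$, and we must show that $s^r f_{2n-2}(z)P = 0$. By Lemma \ref{centre}(ii),
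$$ (g')^{r/2} f_{2n-2}(z) P = f_n(g) f_{n-2}(g') P. $$
Apply Lemma \ref{slope} with $n-1$ in place of $j$, so that $\lambda = r/2$. Part (ii) gives $f_n(g) \in K_{r+\lambda}$, and part (i) then shows that the right-hand side lies in $J_r P$. Since $s^r \in J_{r(1+d')}$ and $r + r(1+d') = D$, we are done.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{ident}]
Define an additive map $\Theta \colon \Z[x,y] \to M$ by $\Theta(x^i y^c) := g^i (g')^c P$. We evaluate it on both sides of \eqref{Psi}.

Write the factors of $\Psi$ as $(x-1)y^c + (y^c-1)$ and $(x^{pc}-1)y + (y-1)$, and multiply out. This expresses $\Psi$ as a sum of products $A(x)B(y)$. By \eqref{levels}, each of them satisfies $A(g)B(g') \in J_{qd+rd'} = J_D$. Hence $\Theta(\Psi) = 0$.

On the right of \eqref{Psi}, $\Theta$ annihilates every multiple of $f_n(y)$. Let $1 \leq j \leq n$ and $c' = c+p^{j-1}$. The two parts of Lemma \ref{centre} give
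\begin{align*}
\Theta\big(x^i y^c F_j(x) f_{j-1}(y)\big) &= g^i \big( (g')^{c'} F_j(z^{c'}) - (g')^c F_j(z^c) \big) P \\
&= g^i (g')^c \big( F_j(z^{c'}) - F_j(z^c) \big) P.
\end{align*}
For $j<n$ this lies in $M'$, by Lemma \ref{error}. For $j=n$ it equals $g^i (g')^c z^{qc} (\zeta-1)P$, which is congruent to $(\zeta-1)P$ modulo $M'$. Therefore $E_n(1,1)(\zeta-1)P \in M'$.

Since $\zeta^p = 1$, we also have $p(\zeta-1)P \in (\zeta-1)^2 M \subset M'$. As $E_n(1,1)$ is coprime to $p$, it follows that $(\zeta-1)P \in M'$. Thus $(\zeta-1)M = I(\zeta-1)M$. Since $I$ acts nilpotently, $(\zeta-1)M = 0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\appendix

\section{Degrees modulo powers of $p$}\label{app}

\subsection{Weight functions}

For $\ell \geq 1$, define functions $W$ and $W_\ell$ on the non-negative integers as follows. Put $W(L) = W_\ell(L) := L$ for $L \leq p$, and for $L \geq 1$ put
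$$ W(L+p-1) := pW(L), \qquad W_\ell(L+p-1) := W_\ell(L) + (p-1)W(\min(L,\ell)). $$
The function $W$ is the analogue here of the weights in Jennings' filtration of a $p$-group \cite{jennings}. It is increasing and convex: its increments are $1$ on $[0,p]$, then $p$ on $[p,2p-1]$, then $p^2$, and so on.

\begin{lemma}[Properties of the weights]\label{weights}\
\begin{itemize}
\item[(i)] $W_\ell$ is increasing and agrees with $W$ on $[0,\ell+p-1]$. Moreover $L = W_1(L) \leq W_2(L) \leq \ldots \leq W(L)$.
\item[(ii)] If $0 \leq x \leq \min(L,L',\ell)$, then $W_\ell(L) + W_\ell(L') \leq W_\ell(x) + W_\ell(L+L'-x)$. In particular $W_\ell$ is superadditive.
\item[(iii)] If $1 \leq \ell \leq k/2$, then $W(\ell) + W_\ell(k-\ell) \leq D(p,k)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the recursions by induction.

(ii) The increments $W_\ell(y+1) - W_\ell(y)$ are non-decreasing for $0 \leq y \leq \ell+p-2$, and have period $p-1$ for $y \geq \ell$. Let $\Sigma(y)$ be the sum of $L-x$ consecutive increments starting at $y$. If $y<\ell$, the increment at $y$ is no larger than any later one, so $\Sigma(y) \leq \Sigma(y+1)$. If $y \geq \ell$, then $\Sigma(\ell) \leq \Sigma(y)$. Indeed, both sums contain the same number of full periods, and the remaining terms of $\Sigma(\ell)$ are the smallest in a period. Hence $\Sigma(x) \leq \Sigma(L')$, which is the claim.

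(iii) Put $B(\ell) := W(\ell) + W_\ell(k-\ell)$. If $k \leq p$, then $B(\ell) = k$. Otherwise let $a := d+(n-1)(p-1)$ and $b := d'+(n-1)(p-1)$. Then $k = a+b+p-1$, and
$$ B(a) = W(a) + W(b) + (p-1)W(a) = D(p,k). $$
If $a < \ell \leq k/2$, then $b \leq \ell \leq k-\ell \leq k-b$, and convexity gives
$$ B(\ell) \leq W(\ell) + W(k-\ell) \leq W(b) + W(a+p-1) = D(p,k). $$

It remains to show that $B(\ell) \leq B(\ell+1)$ for $\ell<a$. Let $\iota := W(\ell+1)-W(\ell)$. Write $k-\ell-1 = L+i(p-1)$ with $\ell+1 \leq L \leq \ell+p-1$. Here $i \geq 1$, since $k \geq 2a+p-1$. Then
\begin{align*}
W_{\ell+1}(k-\ell-1) &= W(L) + i(p-1)W(\ell+1), \\
W_\ell(k-\ell) &\leq W(L+1) + i(p-1)W(\ell).
\end{align*}
By convexity, $W(L+1)-W(L) \leq W(\ell+p)-W(\ell+p-1) = p\iota$. So $B(\ell+1)-B(\ell) \geq \iota + i(p-1)\iota - p\iota \geq 0$.
\end{proof}

\subsection{Digits and monomials}

\begin{definition}\label{F-def}
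For $f \colon \Z^s \to \Z$ and $\nu \geq 0$, let $\deg_\nu f$ be the degree of the map $f/p^{\nu+1} \bmod 1$. Let $\Fcal_\ell(L)$ be the additive group of those $f$ for which
$$ \deg_\nu f \leq W_\ell(L+\nu(p-1)) \quad \text{for all } \nu \geq 0. $$
\end{definition}

These groups increase with $\ell$ and with $L$, and $\Fcal_\ell(L)$ contains the integer polynomials of degree at most $L$. Let $f \in \Fcal_\ell(L)$ and $A \geq 0$. Expand $f$ modulo $p^{A+1}$ by Newton's formula, and group the monomials according to the $p$-adic valuation of their coefficients. This gives
\begin{equation}\label{newton}
f \equiv \sum_{a=0}^A p^a f^{(a)} \pmod{p^{A+1}},
\end{equation}
where $f^{(a)}$ is an integer polynomial of degree at most $W_\ell(L+a(p-1))$.

\begin{lemma}[Digits]\label{digit}\
\begin{itemize}
\item[(i)] A function $m \colon \Z^s \to \Z$ satisfies $pm \in \Fcal_\ell(L)$ if and only if $m \in \Fcal_\ell(L+p-1)$.
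\item[(ii)] Let $f \in \Fcal_\ell(\ell)$, and write $f = u+pm$ with $u$ taking values in $\{0,\ldots,p-1\}$. Then $u \in \Fcal_\ell(\ell)$ and $m \in \Fcal_\ell(\ell+p-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\deg_{\nu+1}(pm) = \deg_\nu m$.

For (ii), let $\chi \colon \Z \to \{0,\ldots,p-1\}$ be the residue map, and let $\partial$ be the difference operator on $\Z$. We have $\partial^2 \chi \equiv 0 \pmod p$. On $p$-periodic functions, $\partial^p = -\sum_{0<i<p} \binom{p}{i}\partial^i$, which is a multiple of $p\partial$. Hence $\partial^{2+\nu(p-1)}\chi \equiv 0 \pmod{p^{\nu+1}}$. So modulo $p^{\nu+1}$, the function $\chi$ agrees with an integer polynomial of degree at most $1+\nu(p-1)$. By \eqref{newton}, $u = \chi(f^{(0)})$, where $f^{(0)}$ has degree at most $W(\ell)$. Thus
$$ \deg_\nu u \leq (1+\nu(p-1))W(\ell) = W_\ell(\ell+\nu(p-1)). $$
This proves the claim for $u$, and the claim for $m$ follows from (i).
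\end{proof}

\begin{lemma}[Monomials]\label{mono}
Let $y_i \in \Fcal_\ell(w_i)$, with $w_i \geq 1$, be finitely many functions. Let $f := \prod_i \binom{y_i}{e_i}$ and $w := \sum_i e_i w_i$.
\begin{itemize}
\item[(i)] One has $f \in \Fcal_\ell(w)$.
\item[(ii)] If $\sum_{i : w_i \geq \ell} e_i \geq 2$, then $\deg_\nu f \leq W(\ell) + W_\ell(w+\nu(p-1)-\ell)$ for all $\nu \geq 0$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\nu$, and put $K := w+\nu(p-1)$. Apply \eqref{newton} to each $y_i$, with $A$ so large that $f \bmod p^{\nu+1}$ depends only on the $y_i \bmod p^{A+1}$. Modulo $p^{\nu+1}$, the function $\binom{y_i}{e_i}$ is then the coefficient of $\tau^{e_i}$ in the formal power series
$$ \prod_{a=0}^A (1+\tau)^{p^a y_i^{(a)}} = \prod_{a=0}^A \sum_{j \geq 0} \binom{y_i^{(a)}}{j} \big((1+\tau)^{p^a}-1\big)^j. $$
This coefficient is a sum of terms indexed by lists of pairs $(a,c)$, where $1 \leq c \leq p^a$ and the numbers $c$ add up to $e_i$. Call $L := w_i + a(p-1)$ the \emph{level} of such a pair. The term attached to a list is $\prod \binom{p^a}{c}$ times an integer polynomial of degree at most $\sum W_\ell(L)$, where the product and the sum run over the list.

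Let $v_p$ denote the $p$-adic valuation. Then $b := v_p\binom{p^a}{c} = a - v_p(c)$. Since $v_p(c)(p-1) \leq c-1$, we have
\begin{equation}\label{level}
L = w_i + v_p(c)(p-1) + b(p-1) \leq c w_i + b(p-1).
\end{equation}
Now multiply over $i$, concatenating the lists. A term can be non-zero modulo $p^{\nu+1}$ only if its numbers $b$ add up to at most $\nu$. In that case its levels add up to at most $K$. By superadditivity its degree is at most $W_\ell(K)$, which proves (i).

For (ii), consider such a term. Suppose first that two of its pairs have level at least $\ell$, and let $L$ be the level of one of them. Then $K-L \geq \ell$. By Lemma \ref{weights}(ii), the degree is at most
$$ W_\ell(L) + W_\ell(K-L) \leq W(\ell) + W_\ell(K-\ell). $$

Otherwise there is exactly one $i$ with $w_i \geq \ell$ and $e_i>0$, and its list is a single pair $(a,c)$ with $c = e_i \geq 2$. For this pair, the two sides of \eqref{level} differ by
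$$ \vartheta := (c-1)w_i - v_p(c)(p-1) \geq (c-1)(\ell-1). $$
So the degree is at most $W_\ell(K-\vartheta)$. If $p \geq 3$ and $\ell \geq 2$, then $\vartheta \geq \ell$, because either $c \geq 3$ or $v_p(c)=0$; this suffices. If $p=2$ or $\ell=1$, we use $\vartheta \geq \ell-1$ together with the identity $W_\ell(K-\ell+1) = W_\ell(K-\ell) + W(\ell)$, which holds in these two cases since $K \geq 2\ell$.
\end{proof}

\end{document}
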